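\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\Q{\mathcal{Q}}
\def\E{\mathcal{E}}
\def\n{\mathbf{n}}

\begin{document}
\title{Beurling primes whose integers have polylogarithmic error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct systems of Beurling generalized primes whose integers
satisfy $N(x)=x+O((\log x)^C)$ and whose primes behave in a prescribed
way. The error in the prime number theorem can have exact order
$x^\alpha$ for any $\alpha\in(1/2,1)$. It can also be as large as
$xe^{-C\sqrt{\log x}}$, which by a theorem of Landau is the worst
possible. As a consequence, $[\alpha,\beta]$-systems exist whenever
$0\le\beta<1/2<\alpha<1$. This settles the existence problem for such
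systems apart from one boundary segment, where existence follows from the
Riemann hypothesis. The primes are selected by a feedback quantizer
modelled on G\"unt\"urk's construction of power series with $\pm1$
coefficients.
\end{abstract}

\section{Introduction}

How much does the even distribution of the integers, taken alone, say
about the primes? Beurling \cite{Beurling} gave this question a precise
form. A {\em system} of primes is any sequence of real numbers
$1<p_1\le p_2\le\cdots$ tending to infinity. Its integers are the finite
products of these primes, counted with multiplicity. Let $N(x)$ be the
number of integers up to $x$, and let
$$
\psi(x)=\sum_{p^k\le x}\log p,\qquad \zeta(s)=\prod_p(1-p^{-s})^{-1}.
$$
Following Hilberdink \cite{Hilberdink}, we speak of an
{\em $[\alpha,\beta]$-system}, where $0\le\alpha,\beta<1$, if for some
$a>0$ each of the estimates
$$
\psi(x)=x+O(x^{\alpha+\epsilon}),\qquad N(x)=ax+O(x^{\beta+\epsilon})
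$$
holds for every $\epsilon>0$ and for no $\epsilon<0$. The Riemann
hypothesis says that the rational primes form a $[1/2,0]$-system. The
problem is to decide which pairs occur. Hilberdink proved that
$\max(\alpha,\beta)\ge1/2$ is necessary, and Broucke, Debruyne and
R\'ev\'esz \cite{BDR} conjectured that it is sufficient.

The first thing to try is to design a continuous density of primes and
sample from it at random. In this way Diamond, Montgomery and Vorhauer
\cite{DMV} found, for every $\beta>1/2$, a system with
$N(x)=ax+O(x^\beta)$ for which the error term of de la Vall\'ee Poussin
cannot be improved. The method was refined in \cite{Zhang,BV}, and it
gives $[\alpha,\beta]$-systems for all $\alpha$ when $\beta\ge1/2$
\cite{BDR}. It stops at $1/2$ because the integers inherit the sampling
noise of the primes. The second thing to try is to perturb the rational
primes. Under the Riemann hypothesis this gives the pairs with
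$\alpha=1/2$, and those with $1/2<\alpha<2/3$ and
$2\alpha/(\alpha+2)\le\beta<1/2$ \cite{BDR}. To our knowledge, no
specified pair with $\beta<1/2$ was known to occur unconditionally, and it
was not known whether $\beta<1/2$ forces a better prime number theorem
than the classical one.

We show that the sampling noise can be removed from the integers almost
entirely.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that each of the following holds
for some system of primes with
\begin{equation}\label{polylog}
N(x)=x+O\big((\log x)^C\big),\qquad x\ge2.
\end{equation}
\begin{enumerate}
\item[(a)] For any given $1/2<\sigma_1<\alpha<1$, one has
$\psi(x)=x-x^\alpha/\alpha+O(x^{\sigma_1})$.
\item[(b)] The function $\zeta$ has zeros $\sigma+it$ with $t$ arbitrarily
large and $\sigma>1-C/\log t$, and
$$\psi(x)-x=\Omega\big(xe^{-C\sqrt{\log x}}\big).$$
\end{enumerate}
\end{theorem}

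\begin{corollary}\label{cor}
There is an $[\alpha,\beta]$-system whenever $0\le\beta<1/2<\alpha<1$.
\end{corollary}

The short deduction is in Section \ref{exponents}. Together with
\cite{BDR}, the corollary proves the conjecture unconditionally off the
segment $\alpha=1/2$, $\beta<1/2$, and in full under the Riemann
hypothesis. We do not obtain that segment unconditionally.

A power of $\log x$ is the natural scale in (\ref{polylog}): Olofsson
\cite{Olofsson} has conjectured that only the rational primes achieve
$N(x)=x+o(\log x)$. As for the primes, the number $1/2$ in (a) cannot be
lowered, and (b) is sharp except for the value of $C$, in view of the
following results.

\begin{theorem}[Landau \cite{Landau}, see also \cite{DMV}; Hilberdink
\cite{Hilberdink}]
If $N(x)=ax+O(x^\beta)$ with $a>0$ and $\beta<1$, then
$\psi(x)=x+O(xe^{-c\sqrt{\log x}})$ for some $c>0$. If moreover
$\beta<1/2$, then $\psi(x)=x+O(x^\alpha)$ holds for no $\alpha<1/2$.
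\end{theorem}

Our method comes from G\"unt\"urk \cite{Gunturk}, who adapted sigma-delta
quantization to approximate a power series by one with $\pm1$
coefficients. He rounds the coefficients in order and feeds the rounding
errors $v$ into later decisions through a causal filter $h$. The total
error is then $(\delta-h)*v$, where $\delta-h$ is designed to vanish at the
point of interest, and an $\ell^1$ bound keeps the quantizer from
overloading. We run such a loop in the algebra of multiplicative
convolution. Each bit decides whether a candidate becomes a prime, and it
is rounded at random as in \cite{DMV}. The new difficulty is that the
quantity to be controlled, $N$, is the convolution exponential of the
quantity being rounded.

\section{Proof of Theorem \ref{main}}

All measures live on $[1,\infty)$ and have locally finite variation. We
write $*$ for multiplicative convolution, $\delta=\delta_1$ for its unit,
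$\exp\mu=\sum_{n\ge0}\mu^{*n}/n!$, and
$$
\mu(x)=\mu([1,x]),\qquad \widehat\mu(s)=\int u^{-s}\,d\mu,\qquad
\|\mu\|_x=\int_{[1,x]}u^{-1}\,d|\mu| .
$$
The last quantity is submultiplicative. If $\mu$ has a density $\mu'$,
then
\begin{equation}\label{young}
(\mu*\nu)'(x)=\int\mu'(x/v)\,\frac{d\nu(v)}v,\qquad
|(\mu*\nu)'(x)|\le\|\nu\|_x\sup_{[1,x]}|\mu'| .
\end{equation}
A system of primes has $N=\exp\Pi$ and $\zeta=\widehat N$, where
$\Pi=\sum_p\sum_{k\ge1}\delta_{p^k}/k$. Throughout, $s=\sigma+it$ and
$\tau=|t|+2$. The letter $X$ denotes a power of $2$, and
$$\ell=\log X,\qquad L=\ell^{700}.$$

Let $g$ be a bounded measurable real function on $[1,\infty)$, and put
$\Pi_g=g\,du$, $N_g=\exp\Pi_g$ and $\zeta_g=\widehat N_g$. We call $g$ a
{\em template} with parameters $\theta\ge0$ and
$\alpha\in(1/2+\theta,1)$ if
\begin{enumerate}
\item[(T1)] $1/2\le g(u)\log u\le3/2$ for large $u$, and
$\Pi_g(x)=\mathrm{li}(x)+O(xe^{-c\sqrt{\log x}})$ for $x\ge2$ and some
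$c>0$;
\item[(T2)] $N_g(x)=a_gx+b_g+O(1/x)$ with $a_g>0$;
\item[(T3)] $\zeta_g(s)-a_g/(s-1)\ll\tau^\theta$ for $\sigma>1/2$, and
$\zeta_g(\alpha)=0$.
\end{enumerate}
We first prove the following statement, and then choose two templates.

\begin{proposition}\label{transfer}
Let $g$ be a template, $1/2+\theta<\sigma_0<\alpha$, and $\epsilon>0$.
There are a system of primes, a number $a^*>0$ and a function $\Xi$
analytic in $\sigma>1/2$ such that $N(x)=a^*x+O((\log x)^{709})$,
$\zeta(\alpha)=0$, and
\begin{equation}\label{approx}
\big|\zeta(s)e^{-\Xi(s)}-\zeta_g(s)\big|\le\epsilon\Big|\frac s{s-1}\Big|,
\qquad \Xi(s)\ll\sqrt{\log\tau},\qquad \sigma_0\le\sigma\le2 .
\end{equation}
\end{proposition}

\paragraph{The algorithm.}
Fix a power of two $x_0\ge2^{24}$ beyond which the inequalities in (T1)
hold. The candidates for primes form a Poisson process $\Q$ on
$(x_0,\infty)$ with intensity $2/\log u$. Each $q\in\Q$ carries an
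independent mark $U_q$, uniform in $[0,1]$. A {\em rule} is a function
$f$, zero on $[1,x_0]$, with $0\le f(u)\le2/\log u$, whose restriction to
each interval $(n,n+1]$ is measurably determined by the marked points up to
the integer $n$. We declare $q$ to be a prime if
$U_q\le\frac12f(q)\log q$. The primes then have predictable intensity $f$.

For any rule and $y\ge x_0$, put
\begin{gather*}
\Pi_y=\sum_{p\le y}\sum_{k\ge1}\frac{\delta_{p^k}}k,\qquad
F_y=\int_{x_0}^y\sum_{k\ge1}\delta_{u^k}\,f(u)\,du,\qquad
\xi_y=\Pi_y-F_y-\Pi_g|_{[1,x_0]},\\
R_y=\exp(\Pi_g+\xi_y),\qquad a(y)=a_g\,e^{\widehat\xi_y(1)} .
\end{gather*}
We omit the index on these measures when $y=\infty$. Thus $\xi$ is the
rounding noise, and $R$ is the template disturbed by that noise. Its
convolution inverse is $M=\exp(-\Pi_g-\xi)$. Also $F'=f+f^\sharp$, where
for $u>x_0$
\begin{equation}\label{powers}
0\le f^\sharp(u)=\sum_{k\ge2}\frac{u^{1/k-1}}kf(u^{1/k})
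\le\frac{\log u}{\sqrt u}\le\frac1{4\log u}.
\end{equation}

We now specify the rule. Feedback starts at $x_1=2^J>x_0$, where $J$ is
large. For $j\ge J$ put $X=2^{j+1}$, $I_j=(X/2,X]$ and $\eta_j=L/(2X)$.
The filter $h_j$ is the multiple of $dv/v$ on $[e^{\eta_j},e^{2\eta_j}]$
for which $\widehat h_j(\alpha)=1$. Its mass is $1+O(\eta_j)$. Define
\begin{gather}
a^*=(1-\alpha)x_1^{\alpha-1}\int_{[1,x_1]}u^{-\alpha}\,dR,\qquad
D_j=\big(R-a(2^j)\,du\big)\big|_{I_j},\nonumber\\
W=\sum_{j\ge J}\Big(h_j*D_j+\big(a(2^j)-a^*\big)\,du|_{I_j}\Big),\qquad
\Delta=-\sum_{n\ge1}\frac{(W*M)^{*n}}n,\nonumber\\
f(u)=g(u)+\Delta'(u)-f^\sharp(u),\quad\mbox{clipped to }[0,2/\log u],
\qquad u>x_0.\label{rule}
\end{gather}
Since $W$ is absolutely continuous and vanishes on $[1,x_1]$, the series
for $\Delta$ is locally finite and $\Delta$ has a density, computed by
(\ref{young}). Convolution with $h_j$ moves every point of $I_j$ to the
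right by at least $1$. Hence $W$, $\Delta$ and $f^\sharp$ on $[1,n+1]$ are
determined by the history up to $n$, and (\ref{rule}) defines a rule
recursively.

Suppose that the clipping acts almost nowhere. Then
$F=\Pi_g|_{(x_0,\infty)}+\Delta$, so $\Pi=\Pi_g+\xi+\Delta$. As
$\exp\Delta=\delta-W*M$, we obtain the basic identity
\begin{equation}\label{identity}
N=R-W=R|_{[1,x_1]}+a^*\,du|_{(x_1,\infty)}+\sum_{j\ge J}(\delta-h_j)*D_j .
\end{equation}
This is the analogue of G\"unt\"urk's formula for the error. The main task
is therefore to show that the quantizer does not overload. For this we
prove three lemmas that hold for every rule. In them, implied constants
and thresholds for $X$ are deterministic and independent of the rule, and
so of $J$.

\paragraph{Estimates for the noise.}
Let $N_\Q$ be the counting measure of the integers generated by all the
candidates.

\begin{lemma}\label{spacing}
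With probability at least $3/4$, the following hold for all $X\ge x_0$.
\begin{enumerate}
\item[(i)] $\Q$ has at most $X$ points up to $X$, and
$\prod_{q\le X}(1-1/q)^{-1}\le\ell^5$.
\item[(ii)] $N_\Q(I)\ll(1+|I|)\,\ell^{19}$ for every interval
$I\subset[1,X]$.
\item[(iii)] Every interval in $[X/2,X]$ of length at most $L$ contains
$O(\ell^{600})$ integers of $\Q$ with no prime factor above $\ell^{150}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The block $(2^k,2^{k+1}]$ has on average at most $3\cdot2^k/k$ points. By
Chebyshev's inequality, with probability at least $0.9$ no block has more
than $4\cdot2^k/k$. Condition on such a sequence of counts. The points can
then be generated independently, and the logarithm of each has density at
most $2/\log2<3$. Label them $q_1,q_2,\dots$ block by block, and let
$q_i^-$ be the left end of the block of $q_i$. Then $q_i^-\ge i$ and
$\prod_{q_i^-\le X}(1-1/q_i^-)^{-1}\le\ell^5$, which gives (i).

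Let $\E$ be the nonrandom set of nonzero exponent vectors $\n=(n_i)$ with
$\prod(q_i^-)^{n_i}\le X$. It accounts for every integer
$q^\n=\prod q_i^{n_i}$ in $(1,X]$. Each $\n\in\E$ has $\sum n_i\le\ell$.
A subspace of dimension $r$ projects injectively onto some $r$
coordinates, so it contains at most $(\ell+1)^r$ members of $\E$. By
Rankin's trick, $|\E|\le X\ell^5$, and for fixed $\sigma\in[2/3,1)$ the
number of members supported in a set $S$ of indices is at most
\begin{equation}\label{rankin}
X^\sigma\prod_{i\in S}\big(1-(q_i^-)^{-\sigma}\big)^{-1}
\le X^\sigma e^{O(|S|^{1-\sigma})}.
\end{equation}
If $\n_1,\dots,\n_r$ are linearly independent and $T$ is an interval, then
\begin{equation}\label{anti}
\mathbb P\{\log q^{\n_1},\dots,\log q^{\n_r}\in T\}\le(3|T|)^r .
\end{equation}
Indeed, we may choose $r$ coordinates on which the determinant is a
nonzero integer and condition on the other $q_i$.

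Cover $[0,\ell]$ by $X^{1+o(1)}$ intervals $T$ of length
$1/(100X\ell^5)$, and let $\E_T=\{\n\in\E:\log q^\n\in T\}$. We exclude two
events. The first is that $\E_T$ has rank at least $\ell$. By
(\ref{anti}) it has probability at most $0.03^\ell\le X^{-3}$. The second
is that $\E_T$ contains $r+4$ independent vectors, with $r\le\ell$, the last
four of which are supported in the union of the supports of the first $r$.
That union has at most $\ell^2$ elements. By (\ref{rankin}) with
$\sigma=2/3$ and (\ref{anti}), the probability is at most
$\sum_r0.03^rX^{-4/3+o(1)}$. Thus, outside probability $X^{-1/3+o(1)}$,
neither event occurs for any $T$.

Consider then a minimal dependent subset of $\E_T$. Write its linear
relation as an equality of two combinations with positive coefficients. The
two sides have the same support. If one side had five or more terms, four
of them together with the other side would be independent and would
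produce the second event. So the subset has at most eight elements. Choose
a basis of the span from $\E_T$. Every member of $\E_T$ is then in the span
of at most seven basis vectors, whence $|\E_T|\le\ell^7(\ell+1)^7$. A unit
interval in $[X/2,X]$ corresponds to $O(\ell^5)$ intervals $T$, so it
contains $O(\ell^{19})$ integers.

For (iii), use (\ref{rankin}) with $S=\{i\le\ell^{150}\}$ and
$\sigma=1-1/300$. There are at most $X^{1-1/300+o(1)}$ vectors to consider.
Cover $[0,\ell]$ by at most $X$ intervals $T$ of length $2L/X$. By
(\ref{anti}), outside probability $X^{-1+o(1)}$ no $T$ receives $600$
independent vectors of this kind. This gives (iii).

The exceptional probabilities are summable over the powers of $2$, so they
total less than $0.1$ beyond a fixed threshold. Below the threshold we use
$|\E|\le X\ell^5$.
\end{proof}

Let $\overline R=N_\Q*\exp H$, where $H=3\,du/\log u$ on $(x_0,\infty)$. By
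(T1) and (\ref{powers}), $\overline R$ dominates $|M|$ and every $|R_y|$.
Since $\overline R\le N_\Q+H*\overline R$, Lemma \ref{spacing} and
(\ref{young}) give
\begin{equation}\label{majorant}
\|\overline R\|_X\le\ell^8,\qquad
\overline R(I)\ll(1+|I|)\,\ell^{19}\quad\mbox{for intervals }I\subset[1,X].
\end{equation}

\begin{lemma}\label{noise}
For every rule, with probability at least $1/2$, the conclusions of Lemma
\ref{spacing} and the following all hold.
\begin{enumerate}
\item[(i)] $\xi(x)\ll x^{2/3}$. The function $\Xi=\widehat\xi$ extends
analytically to $\sigma>1/2$, and $\Xi(s)\ll\sqrt{\log\tau}$ in each
half-plane $\sigma\ge\sigma'>1/2$. With $a=a_ge^{\Xi(1)}$, one has
$a\asymp1$ and $a(y)-a\ll y^{-1/2}\log y$.
\item[(ii)] $R(I)=a|I|+O(L\ell^{-50})$ for all large $X$ and all intervals
$I\subset[X/2,X]$ with $|I|\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Bernstein's inequality for martingales \cite[Lemma 2.1]{Geer} in the
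following form. If $Y$ is real and predictable, $|Y|\le b$, and
$S(x)=\sum_{p\le x}Y(p)-\int_1^xYf\,du$, then
\begin{equation}\label{bernstein}
\mathbb P\Big\{|S(x)|\ge\lambda\mbox{ and }\int_1^xY^2f\,du\le\Sigma
\mbox{ for some }x\Big\}\le2e^{-\lambda^2/(2\Sigma+2b\lambda)} .
\end{equation}

For (i), take for $Y$ the real and imaginary parts of $u^{-it}$ on
$[1,X]$, with $t\in X^{-1}\mathbb Z$. Let $b=1$, $\Sigma=X$ and
$\lambda=20\sqrt{X\log(X+|t|)}+20\log(X+|t|)$. The failure probabilities
are $O((X+|t|)^{-5})$, and their sum over $t$ and $X$ converges. Passing
to a real $t$ costs $O(\ell)$. Using the trivial bound $O(x)$ when $x$ is
bounded or $x<\log\tau$, we get
$$
\sum_{p\le x}p^{-it}-\int_1^xu^{-it}f(u)\,du\ll\sqrt{x\log(x+\tau)}
$$
for all $x$ and $t$, at the cost of an event of probability $0.1$. The
terms of $\xi$ with $k\ge2$ have variation $O(\sqrt x)$ on $[1,x]$. Now (i)
follows by partial summation.

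For (ii), we may assume by (\ref{majorant}) that $I$ is half-open with
integer endpoints. Put $y=\ell^{150}$. As $u$ increases, $R_u$ jumps by
$\sum_{k\ge1}\delta_{p^k}*R_{p-}$ at each prime $p$, and between primes it
changes at the rate $-f(u)\sum_{k\ge1}\delta_{u^k}*R_u$. Therefore
$$
R(I)-R_y(I)=\sum_{y<p\le X}Y(p)-\int_y^XYf\,du,\qquad
Y(u)=\sum_{k\ge1}R_{u-}(u^{-k}I).
$$
At most $\ell$ values of $k$ contribute. For large $X$ and $u>y$,
(\ref{majorant}) gives $|Y(u)|\le b:=L\ell^{-130}$, and (\ref{young})
gives
$$
\int_y^XY^2f\,du\le b\,(\overline R*F)(I)\le bL\ell^8 .
$$
Apply (\ref{bernstein}) to the predictable function
$Y\mathbf 1_{\{|Y|\le b\}}$ on $(y,X]$, with $\lambda=L\ell^{-50}$. The
failure probability is $O(e^{-\ell^{21}})$. This is summable over the at
most $X^2$ intervals and over $X$. So at the cost of another event of
probability $0.1$, we have $|R(I)-R_y(I)|\le L\ell^{-50}$ for all large $X$
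and all $I$.

It remains to evaluate $R_y(I)$, which needs no more randomness. Put
$z=1/\log y$, $E=\exp\xi_y$ and $\overline E=\exp|\xi_y|$. By Lemma
\ref{spacing}(i) we have $\int u^{z-1}d|\xi_y|\ll\log\log y$. Hence, for
large $X$,
\begin{equation}\label{tail}
\int v^{z-1}\,d\overline E\le\ell,\qquad
\int_{v>X^{1/4}}v^{-1}\,d\overline E\le\ell X^{-z/4}\le\ell^{-60}.
\end{equation}
Split $R_y(I)=\int N_g(v^{-1}I)\,dE(v)$ at $v=X^{1/4}$. In the lower range,
(T2) gives $N_g(v^{-1}I)=a_g|I|/v+O(v/X)$, so this range contributes
$a(y)|I|+O(L\ell^{-60})$. By (T1) and (\ref{young}), $N_g-\delta$ has
density $O(\ell^2)$ on $[1,X]$, so the upper range contributes
$E(I)+O(L\ell^{-58})$.

To bound $E(I)$, let $K=F_y+\Pi_g|_{[1,x_0]}$. Then
$|E|\le\exp\Pi_y+|K|*\overline E$. The first term gives $I$ mass
$O(\ell^{600})$ by Lemma \ref{spacing}(iii). The density $K'$ is bounded,
and it is at most $u^{-1/2}\log u$ for $u>y$. Thus $K'(u)\ll u^{-z}$, and
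by (\ref{young}) and (\ref{tail}) the second term has density
$O(\ell X^{-z})$ on $I$. Since $a(y)-a\ll\ell^{-50}$, this proves (ii).
\end{proof}

From now on we work on the event of Lemma \ref{noise}. Define $\kappa>0$ by
$\sigma_0=1/2+\theta+5\kappa$, and put
$$
D=R-a\,du,\qquad m(x)=\int_{[1,x]}v^{-1}\,dM(v).
$$

\begin{lemma}\label{long}
There is $c>0$ such that $m(x)\ll e^{-c(\log x)^{1/3}}$ for $x\ge1$.
Moreover, for $X\ge x_0$ and $\sigma_0\le\sigma\le2$,
\begin{equation}\label{block}
\int_{(X/2,X]}u^{-s}\,dD\ll X^{\sigma_0-\sigma-2\kappa}(1+\tau/X)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The exponential of the measure $(1-1/u)\,du/\log u$ is $\delta+du$, whose
mass on $[1,x]$ is $x$. Subtract $\Pi_g+\xi$ from the former measure and
call the result $\nu$. Then $(\exp\nu)(x)=x\,m(x)$. By (T1) and the
preceding lemmas, $\nu(x)\ll xe^{-c\sqrt{\log x}}$, and
$\|\nu\|_x\ll\log\log x$ for large $x$. Split $\nu=\nu_1+\nu_2$, where
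$\nu_1$ is the part on $[1,x^{1/(2n)}]$. From
$\nu^{*n}=\nu_1^{*n}+\sum_{i<n}\nu_2*\nu_1^{*i}*\nu^{*(n-1-i)}$ we get
$$
\nu^{*n}(x)\ll\sqrt x\,\|\nu\|_x^n
+n\|\nu\|_x^{n-1}\,x\,e^{-c\sqrt{(\log x)/(2n)}} .
$$
Use this for $n\le(\log x)^{1/3}$, and use $|\nu^{*n}(x)|\le x\|\nu\|_x^n$
for larger $n$. Dividing by $n!$ and summing proves the first claim, with
a smaller $c$.

The function $\widehat D(s)=\zeta_g(s)e^{\Xi(s)}-a/(s-1)$ is analytic and
$O(\tau^{\theta+\kappa})$ for $\sigma\ge1/2+\kappa$. Given an interval
$I\subset[X/2,X]$, let $\phi$ equal $1$ on $I$ and fall to $0$ on each side,
linearly in $\log u$, over a length $1/X$ in $\log u$. For
$1/2\le\Re w\le2$,
\begin{equation}\label{cutoff}
\widetilde\phi(w):=\int_0^\infty\phi(u)u^{w-1}\,du
\ll X^{\Re w}\min\big(|w|^{-1},X|w|^{-2}\big).
\end{equation}
Mellin inversion and a shift of the contour give
$$
\int\phi(u)u^{-it}\,dD=\frac1{2\pi i}\int_{\Re w=1/2+\kappa}
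\widetilde\phi(w)\widehat D(w+it)\,dw
\ll X^{1/2+2\kappa}(X+\tau)^{\theta+\kappa}.
$$
Replacing $\phi$ by $\mathbf 1_I$ costs $O(\ell^{19})$, by
(\ref{majorant}). Since $\theta+\kappa<1/2$, partial summation gives
(\ref{block}).
\end{proof}

\paragraph{Stability.}
We now apply the lemmas to the rule (\ref{rule}). By (\ref{block}) and
analytic continuation,
$$
\zeta_g(s)e^{\Xi(s)}=\int_{[1,x_1]}u^{-s}\,dR+\frac{a\,x_1^{1-s}}{s-1}
+\sum_{j\ge J}\int_{I_j}u^{-s}\,dD,\qquad\sigma_0\le\sigma\le2 .
$$
The left side vanishes at $s=\alpha$. The definition of $a^*$ and
(\ref{block}) then show that
\begin{equation}\label{astar}
a^*-a\ll x_1^{\sigma_0-1-2\kappa}.
\end{equation}
In particular $a^*>0$ for large $J$.

Write $W'=w_0+(a-a^*)\mathbf 1_{(x_1,\infty)}$. The density of $h_j*D_j$ at
$u$ is a constant of size $1+O(\eta_j)$ times
$$
\frac1{\eta_ju}\,D_j\big([ue^{-2\eta_j},ue^{-\eta_j}]\big).
$$
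It is supported in $[2^j,2^{j+2}]$, and it is $O(\ell^{-50})$ by Lemma
\ref{noise}. Its total variation as a function of $u$ is
$O(|D_j|(I_j)/L)=O(2^j)$, by (\ref{majorant}). Using Lemma \ref{noise}(i)
for the terms $a(2^j)-a$, we conclude that $w_0(u)\ll(\log u)^{-50}$ and
that $w_0\mathbf 1_{[1,U]}$ has total variation $O(U)$ for every $U$.

Let $x>x_1$ and $U=e^{(\log x)^{1/4}}$. We estimate $(W*M)'(x)$ in three
parts. By (\ref{young}) and (\ref{majorant}), the part of $w_0$ beyond $U$
contributes
$$
O\big((\log U)^{-50}\|M\|_x\big)=O\big((\log x)^{-4}\big).
$$
This is the $\ell^1$ stability estimate. By Fubini's theorem and Lemma
\ref{long}, the part up to $U$ contributes, for almost every $x$,
$$
\int m(x/u)\,d\big(w_0\mathbf 1_{[1,U]}\big)(u)
\ll Ue^{-c(\log(x/U))^{1/3}}\ll(\log x)^{-4}.
$$
The constant part contributes $(a-a^*)\,m(x/x_1)$. This is also
$O((\log x)^{-4})$, by (\ref{astar}) if $x_1\ge\sqrt x$ and by Lemma
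\ref{long} otherwise.

None of these constants depends on $J$. For large $J$ we therefore have
$|W*M|\le V$, where $V=(\log u)^{-2}du$ on $(x_1,\infty)$. Splitting the
integral in (\ref{young}) at $\sqrt x$ shows that
$V*V\le8V/\log x_1\le V/2$. Hence
$$
|\Delta'(u)|\le\frac2{(\log u)^2}\le\frac1{4\log u}
$$
for almost every $u>x_0$. By (T1) and (\ref{powers}), the clipping in
(\ref{rule}) acts almost nowhere. Thus (\ref{identity}) holds.

\begin{proof}[Proof of Proposition \ref{transfer}]
We have
$$
\big((\delta-h_j)*D_j\big)(x)=\int D_j\big((x/v,x]\big)\,dh_j(v)
+O\big(\eta_j|D_j|(I_j)\big)\ll L\ell^8,
$$
because $(x/v,x]\cap I_j$ has length at most $L$. Only those $j$ with
$2^j<x$ contribute, so (\ref{identity}) gives
$N(x)=a^*x+O((\log x)^{709})$. It also gives
$$
\zeta(s)=\int_{[1,x_1]}u^{-s}\,dR+\frac{a^*x_1^{1-s}}{s-1}
+\sum_{j\ge J}\big(1-\widehat h_j(s)\big)\widehat D_j(s).
$$
The terms of the series are $O(L\ell^8X^{-\sigma})$ locally uniformly, so
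this holds for $\sigma>0$. At $s=\alpha$ every term of the series vanishes
and the first two terms cancel. Hence $\zeta(\alpha)=0$.

Finally, $\zeta=\zeta_ge^\Xi-\widehat W$, and
$$
W=\sum_{j\ge J}h_j*(D|_{I_j})
+\sum_{j\ge J}\big(a-a(2^j)\big)(h_j-\delta)*(du|_{I_j})
+(a-a^*)\,du|_{(x_1,\infty)} .
$$
Let $\sigma_0\le\sigma\le2$. We have
$\widehat h_j(s)\ll(1+\tau/X)^{-1}$ and
$\int_{I_j}u^{-s}du\ll X^{1-\sigma}/\tau$. By (\ref{block}) and Lemma
\ref{noise}(i), the $j$th term of each sum has transform
$O((X\tau)^{-\kappa})$. With (\ref{astar}) for the last term, we obtain
\begin{equation}\label{What}
\widehat W(s)\ll(x_1\tau)^{-\kappa}\,|s/(s-1)| .
\end{equation}
Since $e^{-\Xi(s)}\ll\tau^\kappa$ uniformly in $J$, (\ref{approx}) holds for
large $J$.
\end{proof}

The density $a^*$ can be adjusted afterwards. Deleting a prime $p$ replaces
$N(x)$ by $N(x)-N(x/p)$, and adding a prime $q$ replaces it by
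$\sum_{k\ge0}N(x/q^k)$. As $\sum1/p$ diverges, finitely many deletions and
one addition make the density $1$. This costs one more logarithm in the
error, changes $\psi$ by $O(\log x)$, and does not affect the zeros in
$\sigma>0$. So it suffices to prove (a) and (b) for the systems given by the
proposition.

\paragraph{The template for (a).}
Take $g(u)=(1-u^{\alpha-1})/\log u$. Then $\zeta_g(s)=(s-\alpha)/(s-1)$ and
$N_g(x)=(1-\alpha)x+\alpha$, so $g$ is a template with $\theta=0$. Fix
$1/2<\sigma_0<\sigma_2<\sigma_1$. By (\ref{approx}), the function
$Z(s)=(s-1)\zeta(s)e^{-\Xi(s)}$ satisfies
$|Z(s)-(s-\alpha)|\le\epsilon|s|$ for $\sigma_0\le\sigma\le2$. For small
$\epsilon$ the right side is less than $|s-\alpha|/2$ outside a small disc
about $\alpha$. By Rouch\'e's theorem $\zeta$ has exactly one zero in the
strip, and that zero is $\alpha$. Cauchy's estimates for $Z$ and $\Xi$ give
$\zeta'/\zeta\ll\sqrt{\log\tau}$ for $\sigma_2\le\sigma\le3/2$ and
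$|t|\ge2$.

Apply Mellin inversion to $-\zeta'/\zeta$, with a cutoff that equals $1$ on
$(0,x]$ and falls linearly in $\log u$ to $0$ at $xe^{1/x}$. It obeys
(\ref{cutoff}) with $x$ in place of $X$. By the estimate for $N$, it alters
$\psi(x)$ by at most a power of $\log x$. Moving the contour to
$\sigma=\sigma_2$ gives
$\psi(x)=x-x^\alpha/\alpha+O(x^{\sigma_2}\log^2x)$, which proves (a).

\paragraph{The template for (b).}
We use the function
$$G(z)=1-\int_1^2e^{-zv}\,dv$$
of Diamond, Montgomery and Vorhauer \cite{DMV}, and their product
construction with different parameters. The function $G$ has a simple zero
at $0$. It has no other zero in $\Re z\ge0$, where the integral otherwise has
modulus less than $1$. For $k\ge1$ put
$$
\lambda_k=10^k,\qquad\gamma_k=e^{100\lambda_k},\qquad
\rho_k=1-\frac4{\lambda_k}+i\gamma_k,\qquad
\mu_k=\frac{u^{\rho_k-1}}{\lambda_k}\,du\ \mbox{ on }
[e^{\lambda_k},e^{2\lambda_k}],
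$$
so that $1-\widehat\mu_k(s)=G(\lambda_k(s-\rho_k))$. Let $\chi_n$ be the
$n$-fold additive convolution of $\mathbf 1_{[1,2]}$, and let
$\omega=\sum_{n\ge1}\chi_n/n$. Each $\chi_n$ is supported in $[n,2n]$, is at
most $1$, and has variation at most $2$. Hence $0\le\omega\le2$, $\omega$
vanishes below $1$, and its variation on $[0,v]$ is at most $2v$. Define$$
g(u)=\frac{1-u^{-1/4}}{\log u}-\sum_{k\ge1}\frac2{\lambda_k}\,
\omega\Big(\frac{\log u}{\lambda_k}\Big)\,\Re\,u^{\rho_k-1}.
$$
The $k$th term of the sum is the density of
$\sum_n(\mu_k^{*n}+\overline\mu_k^{\,*n})/n$. Therefore
\begin{equation}\label{product}
\zeta_g(s)=\frac{s-3/4}{s-1}\prod_{k\ge1}
G\big(\lambda_k(s-\rho_k)\big)\,G\big(\lambda_k(s-\overline\rho_k)\big).
\end{equation}
We check that $g$ is a template with $\alpha=3/4$ and $\theta=1/50$.

For (T1), put $v_k=(\log u)/\lambda_k$. The sum in $g$, multiplied by
$\log u$, is at most $\sum_{v_k\ge1}4v_ke^{-4v_k}<0.1$ in modulus. The
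integral of its $k$th term over $[1,x]$ is
$O(\lambda_k^{-1}x^{1-4/\lambda_k})$ trivially, and $O(x\log x/\gamma_k)$ by
integration by parts. Use the first bound when
$\lambda_k\le\sqrt{\log x}$ and the second otherwise.

For (T2), let $P_k$ be the convolution of the factors
$(\delta-\mu_i)*(\delta-\overline\mu_i)$ with $i\le k$, and let $P$ be the
limit. Then $P_k-P_{k-1}$ is supported in $[1,e^{5\lambda_k}]$ and has the
form $\mu_k*\nu_1+\overline\mu_k*\nu_2$, where $\nu_1$ and $\nu_2$ have total
variation at most $4^ke^{5\lambda_k}\le e^{6\lambda_k}$. For $z\in\{0,1\}$
and every interval $I$ we have
$|\int_Iu^{-z}d\mu_k|\le2e^{2\lambda_k}/\gamma_k$. Thus
$$
\int_x^\infty u^{-z}\,dP\ll\sum_{k:\ e^{5\lambda_k}>x}e^{-92\lambda_k}
\ll x^{-2}.
$$
Since $N_g(x)=\int_{[1,x]}\big(\frac x{4u}+\frac34\big)dP(u)$, we get (T2),
with $a_g=\frac14\prod_k|1-\widehat\mu_k(1)|^2>0$.

For (T3), note that
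\begin{equation}\label{muk}
|\widehat\mu_k(s)|\le\gamma_k^{1/50}\min\big(1,2/|t-\gamma_k|\big),
\qquad\sigma\ge0 .
\end{equation}
For given $t$, at most one factor of the infinite product has
$|t\mp\gamma_k|<\gamma_k/2$, and that factor is $O(\tau^{1/50})$. The others
are $1+O(\gamma_k^{-1/2})$.

Apply Proposition \ref{transfer} with $\sigma_0=2/3$, and write
$s=1+i\gamma_k+z/\lambda_k$. By (\ref{product}) and (\ref{muk}),
$\zeta_g(s)\to G(z+4)$ uniformly in $|z|\le6$ as $k\to\infty$. Choose
$4<r'<r<5$ so that $-4$ is the only zero of $G(z+4)$ in $|z|\le r$. Take
$\epsilon$ so small that $|G(z+4)|>4\epsilon$ when $|z|\le r$ and
$|z+4|\ge r'-4$. For large $k$, Rouch\'e's theorem shows that $\zeta$ has
exactly one zero $z_k$ in $|z|\le r$, and that $3<|z_k|<r'$. These are the
zeros required in (b).

On $|z|=r$ the function $\lambda_k^{-1}\zeta'(s)/\zeta(s)$ is bounded
uniformly in $k$, by (\ref{approx}) and Cauchy's estimates. Its $n$th Taylor
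coefficient in $z$ is therefore $-z_k^{-n-1}+O(r^{-n})$, which has modulus at
least $5^{-n}$ for large $n$. Suppose that
$\psi(x)-x\ll xe^{-70\sqrt{\log x}}$. Differentiating
$$
-\frac{\zeta'(s)}{\zeta(s)}=\frac s{s-1}
+s\int_1^\infty\big(\psi(x)-x\big)x^{-s-1}\,dx
$$
and letting $\sigma$ decrease to $1$, we find that
$$
(\zeta'/\zeta)^{(n)}(1+i\gamma_k)\ll n!+\gamma_k\,(2n+1)!\,70^{-2n}.
$$
The Taylor coefficient is this derivative divided by $n!\,\lambda_k^{n+1}$.
Take $n=100\lambda_k$, so that $\gamma_k=e^n$, and use
$(2n+1)!/n!\le(3n)^{n+1}$. The coefficient is then $O((300e/4900)^n)$. As
$300e/4900<1/5$, this is a contradiction for large $k$. Theorem \ref{main}
is proved. \hfill$\Box$

\section{Remarks}

\subsection{Explicit constants}

The proof gives $C=710$ in Theorem \ref{main}, and we have not tried to
economize. Most of the loss comes from Lemma \ref{spacing}(iii), where
integers are counted through the dimension of the span of their exponent
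vectors.

\subsection{Systems with prescribed exponents}\label{exponents}

We deduce Corollary \ref{cor}. The system in Theorem \ref{main}(a) is an
$[\alpha,0]$-system, since the jumps of $N$ rule out a negative exponent. For
$0<\beta<1/2$ we use a familiar device, which also appears in \cite{BDR}.
Choose an integer $r$ larger than the order of vanishing of $\zeta$ at
$\beta$, and adjoin $r$ copies of $p^{1/\beta}$ for every rational prime $p$.
This changes $\psi$ by $O(x^\beta)$. Write $d_r$ for the $r$-fold divisor
function and $\zeta_{\mathbb Q}$ for Riemann's zeta function. The new
integers are counted by
$$
\sum_{n\le x^\beta}d_r(n)\,N(xn^{-1/\beta})
=\zeta_{\mathbb Q}(1/\beta)^r\,x+O(x^{\beta+\epsilon}).
$$
The new zeta function $\zeta(s)\zeta_{\mathbb Q}(s/\beta)^r$ has a pole at
$\beta$, so the exponent cannot be lowered. \hfill$\Box$

\subsection{The critical line}

The rule (\ref{rule}) and the event in Lemma \ref{noise} do not involve
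$\sigma_0$. For the systems in Theorem \ref{main}(a), the estimate
(\ref{What}) therefore holds for every $\sigma_0\in(1/2,\alpha)$, with a
constant depending on $\sigma_0$. It follows that
$\zeta(s)e^{-\Xi(s)}\to1$ as $|t|\to\infty$ in each strip
$\sigma_0\le\sigma\le2$. So in every half-plane $\sigma\ge\sigma_0>1/2$ these
zeta functions have finitely many zeros and satisfy the Lindel\"of bound
$\zeta(s)\ll|t|^\epsilon$ for $|t|\ge1$.

To exclude the unwanted zeros, however, we had to choose $J$ in terms of
$\sigma_0$. This is why the argument does not reach $\alpha=1/2$. We leave
open the unconditional construction of a $[1/2,\beta]$-system with
$\beta<1/2$.

\end{document}
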